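\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\lc}{\mathrm{lc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{ass}{Assumption}
\newtheorem{rem}{Remark}

\begin{document}

\title[Failure of Partial Regularity for Inner Variations]{Failure of Partial Regularity for the Scalar Inner Variation Equation}
\author{Claude}
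\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We show that in dimension $n\ge3$ there is no partial regularity for scalar solutions of the inner variation equation
$$
\dv\big(|\nabla u|^2I-2\nabla u\otimes\nabla u\big)=0.
$$
Arbitrarily close in $H^1$ to a given harmonic function we find Lipschitz solutions whose energy density is discontinuous everywhere, solutions in every $W^{1,q}$, $q<\infty$, that are Lipschitz in no ball, and solutions that are unbounded in every ball. The same three kinds of solutions occur in the one-phase Bernoulli problem. Lipschitz counterexamples exist for every increasing isotropic integrand with positive second derivative, apart possibly from the conformally invariant one. In particular they exist for the area.
\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to determine how much regularity a scalar function gains from being critical under deformations of its domain. We first prove a flexibility theorem for general isotropic energies. We then turn to the Dirichlet energy and the Bernoulli problem, where we also treat unbounded gradients.

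Let $\Omega\subset\R^n$ be bounded and open. We call $u:\Omega\to\R$ \emph{stationary} for the energy $\int F(|\nabla u|)$ if $S(\nabla u)$ is locally integrable and
\begin{equation}\label{main}
\dv S(\nabla u)=0\quad\textrm{in }\Omega
\end{equation}
in the sense of distributions. Here the \emph{stress} $S$ is given by
$$
S(v)=F(|v|)I-|v|F'(|v|)\frac{v}{|v|}\otimes\frac{v}{|v|},\qquad S(0)=F(0)I.
$$
Equation \eqref{main} says that the first variation of the energy vanishes when $u$ is composed with a compactly supported flow. For the Dirichlet energy $F(r)=r^2$ it reads
\begin{equation}\label{dir}
\dv\big(|\nabla u|^2I-2\nabla u\otimes\nabla u\big)=0,
\end{equation}
and for the Alt--Caffarelli energy $\int|\nabla u|^2+\chi_{\{u>0\}}$ the corresponding equation is
\begin{equation}\label{bern}
\dv\big((|\nabla u|^2+\chi_{\{u>0\}})I-2\nabla u\otimes\nabla u\big)=0.
\end{equation}

A $C^2$ solution of \eqref{dir} is harmonic. A weak solution need not be $C^1$, since $S(-v)=S(v)$ allows one to fold a harmonic function $h$ into $|h|$. Folding does not change $|\nabla h|$, however. As \eqref{dir} consists of $n$ equations for one unknown, one might expect that $|\nabla u|$ is always bounded and continuous, at least outside a small closed set. We show that this is false in every dimension $n\ge3$.

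\subsection{Known results}
In the plane the expectation is correct, because \eqref{dir} says that $(\partial_zu)^2$ is holomorphic. The equation arises there in the study of limiting Ginzburg--Landau vorticities by E. Sandier and S. Serfaty \cite{SaSe}, and R. Rodiac \cite{Ro} described the solutions whose Laplacian is a measure. Lipschitz regularity for a class of planar inner variational systems is due to T. Iwaniec, L. Kovalev and J. Onninen \cite{IKO}.

Minimizers of the Alt--Caffarelli energy are Lipschitz \cite{AC}. D. Kriventsov and G. S. Weiss \cite{KW} proved rectifiability of the free boundary for solutions of \eqref{bern} that are Lipschitz, and $C^2$ in $\{u>0\}$. They conjectured that Lipschitz continuity does not follow from stationarity. G. De Philippis, J. Hirsch and M. Nahon \cite{DHN} then showed that it does follow when $n=2$, for every $H^1$ solution. In all dimensions, D. Restrepo \cite{Re} proved that non-negative H\"older continuous solutions are Lipschitz provided that they are harmonic in $\{u>0\}$. In \cite[Section 1.1]{Re} he records as open whether, for $n\ge3$, regularity can be obtained from stationarity alone, even for \eqref{dir}.

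Irregular \emph{vector valued} solutions of inner variation equations were given by J. Sivaloganathan and S. Spector \cite{SiSp}. For the Euler--Lagrange systems of quasiconvex energies, S. M\"uller and V. \v Sver\'ak \cite{MS} disproved partial regularity by convex integration. Our construction belongs to this circle of ideas, although the unknown is scalar and the energy is convex.

We consider integrands $F\in C^1([0,\infty))\cap C^2((0,\infty))$ with $F'>0$ and $F''>0$ on $(0,\infty)$.

\begin{definition}\label{adm}
An interval $J=(\alpha,\beta)$, $0\le\alpha<\beta<\infty$, is admissible if $(n-1)F'(r)\ne rF''(r)$ for all $r\in J$.
\end{definition}

Admissible intervals exist unless $F(r)=c_1r^n+c_2$. Every interval is admissible for $F(r)=r^p$ with $1<p\ne n$, and for the area integrand $\sqrt{1+r^2}$.

\begin{thm}[Lipschitz solutions]\label{thm1}
Let $n\ge3$ and let $J=(\alpha,\beta)$ be admissible. There is $c=c(n,F,J)>0$ with the following property. If $g\in C^1(\R^n)$ satisfies $|\nabla g|\le c$ in $\Omega$, and $\e>0$, then \eqref{main} has a Lipschitz solution $u$ with $u=g$ on $\partial\Omega$, $|u-g|\le\e$ in $\Omega$, and
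$$
\essinf_B|\nabla u|=\alpha,\qquad\esssup_B|\nabla u|=\beta\qquad\textrm{for every ball }B\subset\Omega.
$$
\end{thm}

For $F(r)=r^p$, $p\ne n$, multiples of solutions are solutions. Hence every continuous function on $\overline\Omega$ is a uniform limit of Lipschitz stationary functions.

For the Dirichlet energy we can also approximate in the energy norm, and we can rule out each step of the usual regularity scale.

\begin{thm}[The Dirichlet energy]\label{thm2}
Let $n\ge3$, let $h\in C^1(\R^n)$ be harmonic in $\Omega$, and let $\delta>0$. For each of the following properties, \eqref{dir} has a solution $u\in h+H^1_0(\Omega)$ with that property and with $\int_\Omega|\nabla(u-h)|^2=\delta$.
\begin{enumerate}
\item[(a)] There is $L>0$ such that $\essinf_B|\nabla u|=0$ and $\esssup_B|\nabla u|=L$ for every ball $B\subset\Omega$.
\item[(b)] $\nabla u\in L^q(\Omega)$ for all $q<\infty$, but $\nabla u\notin L^\infty(B)$ for every ball $B\subset\Omega$.
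\item[(c)] $u\notin L^\infty(B)$ and $\nabla u\notin L^q(B)$ for every ball $B\subset\Omega$ and every $q>2$.
\end{enumerate}
\end{thm}

\begin{cor}[The Bernoulli problem]\label{cor1}
Let $n\ge3$ and let $A\subset\R^n$ be a closed set that contains $\{x_n\le0\}$ and satisfies $|A\cap\{x_n>0\}|=0$. For each of (a), (b), (c) there is a solution $0\le u\in H^1(B_1)$ of \eqref{bern} in $B_1$ which has that property in $\Omega=B_1\setminus A$. Its zero set is $A\cap B_1$, up to a null set in case (c).
\end{cor}

\begin{rem}
Case (b) shows that the Lipschitz theorem of \cite{DHN} does not extend beyond the plane, and that harmonicity cannot be dropped from the theorem of \cite{Re}. Case (a) shows that the free boundary of a Lipschitz solution can contain an arbitrary closed null subset of the upper half ball. Our solutions are harmonic in no ball of $\{u>0\}$, so they lie outside the classes studied in \cite{KW} and \cite{Re}.
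\end{rem}

\begin{rem}
For $H^1$ solutions of \eqref{dir} the quantity $r^{2-n}\int_{B_r(x)}|\nabla u|^2$ is non-decreasing in $r$, and so $u$ is locally in $BMO$; see \cite{Ev}. Thus $u\in L^q_{\rm loc}$ for all $q<\infty$, and (c) is as bad as the Lebesgue scale permits. The conformally invariant integrand $r^n$ has a trace free stress, and we do not treat it.
\end{rem}

\subsection{Notation and assumptions}
From now on $n\ge3$, the set $\Omega$ is non-empty, bounded and open, and $F$ is as above. Balls are open and $B_r=B_r(0)$. We write $\Sym$ for the symmetric $n\times n$ matrices with the Euclidean norm, and we put
$$
\mu(r)=F(r)-rF'(r),\qquad\theta(r)=nF(r)-rF'(r).
$$
Then $S(v)v=\mu(|v|)v$ and $\tr S(v)=\theta(|v|)$. We have $\mu'<0$, and $J$ is admissible exactly when $\theta'\ne0$ on $J$.

\section{Discussion and background}
Following the approach of \cite{DS}, we regard the stress as a separate unknown. Let
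$$
\E=\R^n\times\Sym,\qquad k(v)=(v,S(v)),\qquad K=k(\R^n),\qquad K_J=\{k(v):|v|\in J\}.
$$
The \emph{state} of a pair $y=(u,\sigma)$ is the $\E$-valued function $\hat y=(\nabla u,\sigma)$. To solve \eqref{main} is to find a pair with $\dv\sigma=0$ and $\hat y\in K$ almost everywhere. The jumps that the state can make across a hyperplane form the cone
$$
\Lambda=\{(s\xi,D)\in\E:\ s\in\R,\ |\xi|=1,\ D\xi=0\}.
$$
It contains all $(v,0)$, and all $(0,D)$ with $\det D=0$. In particular it spans $\E$.

\begin{definition}
A subset of $\E$ is lamination convex if it contains the segment $[p,q]$ whenever it contains $p$ and $q$ and $p-q\in\Lambda$. For $A\subset\E$ let $A^{(0)}=A$, and let $A^{(j+1)}$ be the union of all such segments with endpoints in $A^{(j)}$. Then $A^{\lc}=\bigcup_jA^{(j)}$ is the smallest lamination convex set containing $A$.
\end{definition}

By translating segments one sees that $A^{(j)}$ and $A^{\lc}$ are open when $A$ is open, and that the interior of a lamination convex set is lamination convex. The next notion is a form of Gromov's in-approximation \cite{Gr,MS}.

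\begin{definition}
Let $K'\subset K$ be closed. A set $U\subset\E$ is generated by $K'$ if it is non-empty, bounded, open and connected, and
$$
U=\{p\in U:\dist(p,K')<\delta\}^{\lc}\qquad\textrm{for every }\delta>0.
$$
\end{definition}

The main difficulty is to find such a set. A fine zigzag with gradients $\pm re$ has mean gradient zero and constant stress. Two zigzags of the same slope, in different directions, exert the same traction on a hyperplane containing both directions. For $n\ge3$ such a hyperplane exists, so the zigzags can be layered. Varying the slope as well, one reaches an open set of mean stresses, but only with mean gradient zero.

To move the gradient, we layer such a mixture with an affine function. This allows small mean gradients along the lowest eigenvector of the stress. The slope of that eigenvector turns out to be strictly convex along suitable lines of stresses. One more layering therefore produces mean gradients that are not eigenvectors, and this opens up the remaining $n-1$ directions. The argument is carried out in Proposition \ref{key}.

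\section{Preliminaries}
This section contains three lemmas on compactly supported perturbations. The first two are standard in convex integration; compare \cite{MS,DS}.

For an open set $G$, let $\PP(G)$ be the space of pairs $w=(\phi,\tau)\in C^\infty_c(G;\R\times\Sym)$ with $\dv\tau=0$. Since $\tau_{ij}=\sum_l\partial_l(x_j\tau_{il})$, we have $\int\hat w=0$. For $w\in\PP(B_1)$ we put
$$
w_{x_0,r}(x)=\Big(r\phi\Big(\frac{x-x_0}{r}\Big),\tau\Big(\frac{x-x_0}{r}\Big)\Big)\in\PP(B_r(x_0)).
$$
Given $(s\xi,D)\in\Lambda$ and $\psi\in C_c^\infty(B_1)$, set
\begin{equation}\label{pot}
\phi=s\,\xi\cdot\nabla\psi,\qquad
\tau=(\Delta\psi)D-D\nabla^2\psi-\nabla^2\psi\,D+(D:\nabla^2\psi)I.
\end{equation}
The divergences of the first two terms of $\tau$ cancel, and so do those of the last two. Hence $w=(\phi,\tau)\in\PP(B_1)$. The state $\hat w$ is a linear function of $\nabla^2\psi$, and it equals $(s\xi,D)$ where $\nabla^2\psi=\xi\otimes\xi$.

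\begin{lem}\label{wave}
Let $p=(1-t)p_0+tp_1$ with $0<t<1$ and $p_1-p_0\in\Lambda$, and let $\delta>0$. There is $w\in\PP(B_1)$ such that $p+\hat w$ is everywhere within $\delta$ of $[p_0,p_1]$. Moreover it is within $\delta$ of $p_0$ on a fraction at least $1-t-\delta$ of $B_1$, and within $\delta$ of $p_1$ on a fraction at least $t-\delta$. If $p_1-p_0=(0,D)$, then $\phi=0$.
\end{lem}

\begin{proof}
Write $p_1-p_0=(s\xi,D)$. Take the $1$-periodic step function with values $-t$ and $1-t$ on intervals of lengths $1-t$ and $t$. It has mean zero, so a fine mollification of it is the second derivative of a smooth periodic function $\omega$. Let $\zeta\in C_c^\infty(B_1;[0,1])$ equal $1$ outside a set of small measure. Use \eqref{pot} with $\psi=m^{-2}\zeta(x)\omega(m\xi\cdot x)$. Then
$$
\hat w=\zeta(x)\,\omega''(m\xi\cdot x)(p_1-p_0)+O(1/m),
$$
and it suffices to take $m$ large.
\end{proof}

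\begin{lem}\label{osc}
Let $A\subset\E$ be open and $U=A^{\lc}$. Let $G\subset\R^n$ be bounded and open, let $z:G\to U$ be continuous, and let $\delta>0$. There is $w=(\phi,\tau)\in\PP(G)$ such that
$$
z+\hat w\in U\ \textrm{ in }G,\qquad|\{x\in G:z+\hat w\notin A\}|<\delta,\qquad|\phi|<\delta.
$$
It is a finite sum of perturbations supported in disjoint balls of radius less than $\delta$.
\end{lem}

\begin{proof}
Call $p\in U$ \emph{good} if for each $\gamma>0$ there is $w\in\PP(B_1)$ such that $p+\hat w$ lies in $U$ everywhere, and in $A$ on a compact set $C\subset B_1$ with $|C|>(1-\gamma)|B_1|$.

Suppose first that all values of $z$ are good. Given $x_0\in G$, take $w$ and $C$ for $p=z(x_0)$. The sets $A$ and $U$ are open and $z$ is continuous. So for all small $r$, the function $z+\hat w_{x_0,r}$ lies in $U$ on $B_r(x_0)$ and in $A$ on $x_0+rC$, and the first component of $w_{x_0,r}$ is smaller than $\delta$ in modulus. By Vitali's theorem, finitely many disjoint balls of this kind cover $G$ up to measure $\delta/2$. Taking $\gamma|G|<\delta/2$ and summing the perturbations gives the conclusion.

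It remains to see that all points of $U$ are good. Those of $A$ are. Assume that those of $A^{(j)}$ are, and let $p\in A^{(j+1)}\setminus A^{(j)}$. Lemma \ref{wave} gives $w\in\PP(B_1)$ such that $p+\hat w$ lies in $U$, and lies in $A^{(j)}$ on an open subset of $B_1$ of almost full measure. Applying the previous paragraph on that subset shows that $p$ is good.
\end{proof}

\begin{lem}\label{reach}
Let $\U\subset\E$ be open and connected, and let $p,q\in\U$. There is $w\in\PP(B_1)$ such that $p+\hat w\in\U$ everywhere and $p+\hat w(0)=q$.
\end{lem}

\begin{proof}
By \eqref{pot}, the image of the linear map $w\mapsto\hat w(0)$ contains $\Lambda$, so the map is onto $\E$. Hence there is $C$ such that each $e\in\E$ equals $\hat w^e(0)$ for some $w^e\in\PP(B_1)$ with $|\hat w^e|\le C|e|$.

Join $p$ to $q$ by a path whose $d$-neighborhood lies in $\U$, and choose points $p=p_0,\dots,p_m=q$ on it with $C|p_{i+1}-p_i|<d/2$. Suppose that $w$ has the required properties for the pair $p,p_i$. Take $r<1$ with $|p+\hat w-p_i|<d/2$ in $B_r$, and put $e=p_{i+1}-p_i$. Then $w+w^e_{0,r}$ has them for the pair $p,p_{i+1}$.
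\end{proof}

\section{Generated sets yield solutions}\label{seciter}
Here we show how to pass from generated sets to exact solutions while imposing countably many extra conditions. The scheme is the controlled weak convergence of \cite{MS}, adapted to allow unbounded states.

\begin{ass}\label{ass}
The sets $U_1\subset U_2\subset\cdots$ are generated by a closed set $K'\subset K$. There is an affine function $\ell:\E\to\R$ with $|p|\le\ell(p)$ on their union $\U$.
\end{ass}

If all the $U_m$ coincide, $\ell$ can be taken constant. Let $X=W^{1,1}(\Omega)\times L^1(\Omega;\Sym)$.

\begin{definition}
A subsolution is a pair $y=(g,\sigma)$ with $g\in C^1(\R^n)$, $\sigma\in C(\overline\Omega;\Sym)$, $\dv\sigma=0$ in $\Omega$, and $\hat y(\overline\Omega)\subset\U$.

A weakly open set $\G\subset X$ is accessible if for every subsolution $y$ there is $x_0\in\Omega$ with the following property. For all small $\delta>0$ there is $w=(\phi,\tau)\in\PP(B_\delta(x_0))$ such that $\phi\ge-\delta$ and $y+w$ is a subsolution belonging to $\G$.

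It is uniformly accessible if one can also arrange that $\phi\le\delta$ and that $\hat y+\hat w$ takes its values in some $U_m$ with $m$ independent of $\delta$.
\end{definition}

By compactness, the state of any subsolution takes its values in a single $U_m$.

\begin{lem}\label{avg}
Let $Q\subset\Omega$ be a ball and let $H\subset\E$ be an open set that meets $\U$. Let $\G(Q,H)$ be the set of $y\in X$ such that the mean of $\hat y$ over some ball contained in $Q$ belongs to $H$. Then $\G(Q,H)$ is uniformly accessible.
\end{lem}

\begin{proof}
The set is a union of weakly open sets. Let $y$ be a subsolution and $x_0$ the center of $Q$. Apply Lemma \ref{reach} with $p=\hat y(x_0)$ and $q\in H\cap\U$. The ranges of $\hat y$ and $p+\hat w$ are compact subsets of one $U_m$. For all small $r$, the state of $y+w_{x_0,r}$ therefore lies in $U_m$. It is continuous and equals $q$ at $x_0$, and the first component of $w_{x_0,r}$ is $O(r)$.
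\end{proof}

\begin{prop}\label{iter}
Let Assumption \ref{ass} hold. Let $y_0=(g,\sigma_0)$ be a subsolution, let $\e:\Omega\to(0,\infty)$ be continuous, and let $\G_1,\G_2,\dots$ be accessible. Then there are subsolutions $y_k\in y_0+\PP(\Omega)$ converging in $X$ to a pair $y=(u,\sigma)$ such that
$$
y\in\bigcap_k\G_k,\qquad\hat y\in K'\ \textrm{ a.e.},\qquad u\ge g-\e\ \textrm{ a.e.}
$$
In particular $u$ solves \eqref{main}. If all the $\G_k$ are uniformly accessible, we can also have $u\le g+\e$ and $\nabla u\in L^q(\Omega)$ for all $q<\infty$.
\end{prop}

\begin{proof}
Choose $m_0$ with $\hat y_0(\overline\Omega)\subset U_{m_0}$ and put $\N_0=X$. We construct subsolutions $y_k=(u_k,\sigma_k)$, balls $B^k\subset\Omega$, integers $m_k\ge m_{k-1}$, and weakly open sets $\N_k\subset\N_{k-1}$ containing $y_k$, with the following properties.
\begin{enumerate}
\item[(i)] For $0\le j\le k$, we have $\hat y_k\in U_{m_j}$ on $\Omega\setminus(B^{j+1}\cup\dots\cup B^k)$.
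\item[(ii)] $|\{\dist(\hat y_k,K')\ge2^{-k}\}|<2^{-k}$, and $u_k-u_{k-1}\ge-2^{-k}\e$.
\item[(iii)] The closure of $\N_k$ lies in $\G_k$, and every $y\in\N_k$ satisfies
$$
\int_{B^k}\ell(\hat y)<2^{-k},\qquad\|\mathcal A_k\hat y-\hat y_k\|_{L^1}<2^{-k}.
$$
\end{enumerate}
Here $\mathcal A_k$ averages over the intersections of $\Omega$ with the cubes of a grid of mesh at most $2^{-k}$.

Given $y_{k-1}$, use the accessibility of $\G_k$ to get a subsolution $y'=y_{k-1}+w\in\G_k$ with $w\in\PP(B^k)$, where $B^k=B_\delta(x_0)$. Since $\ell$ is affine and $\int\hat w=0$,
$$
\int_{B^k}\ell(\hat y')=\int_{B^k}\ell(\hat y_{k-1}),\qquad\int|\hat w|\le2\int_{B^k}\ell(\hat y_{k-1}).
$$
So $w\to0$ in $X$ as $\delta\to0$. Fix $\delta$ so small that $y'\in\N_{k-1}$, that $\int_{B^k}\ell(\hat y')<2^{-k}$, and that $\delta\le2^{-k-1}\e$ on $B^k$. Choose $m_k\ge m_{k-1}$ with $\hat y'(\overline\Omega)\subset U_{m_k}$. Then $y'$ satisfies (i). Let $\N'\subset\N_{k-1}$ be a weakly open neighborhood of $y'$ whose closure lies in $\G_k$ and on which the first inequality in (iii) holds.

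Put $B^0=\Omega$. For $0\le j\le k$, let $G_j$ be the set of $x\in\Omega\setminus\bigcup_{i=1}^k\partial B^i$ for which $j$ is the largest index with $x\in B^j$. These sets are open and disjoint, and they cover $\Omega$ up to a null set. Apply Lemma \ref{osc} on each $G_j$ with
$$
z=\hat y',\qquad A=\{p\in U_{m_j}:\dist(p,K')<2^{-k}\},\qquad A^{\lc}=U_{m_j}.
$$
We apply it on a relatively compact open subset of $G_j$ of almost full measure, where $\e$ is bounded below. Add the resulting perturbations to $y'$ to get $y_k$. Their states are bounded by the diameter of $U_{m_k}$ and have mean zero on each of the small balls that support them. Hence they tend weakly to zero in $X$ as the parameter in Lemma \ref{osc} tends to zero. For a small value of the parameter, $y_k$ lies in $\N'$ and satisfies (i) and (ii).

Finally choose the grid so fine that $\|\mathcal A_k\hat y_k-\hat y_k\|_{L^1}<2^{-k}$, and let $\N_k$ be the part of $\N'$ where the second inequality in (iii) holds. It is weakly open because $\mathcal A_k$ has finite rank. This completes the construction.

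Let $C_j=1+\sup\{|p|:p\in U_{m_j}\}$. By (i) and (iii), for all $j$ and $k$,
$$
\int_{\{|\hat y_k|>C_j\}}|\hat y_k|\le\sum_{j<i\le k}\int_{B^i}\ell(\hat y_k)\le2^{-j}.
$$
So the $\hat y_k$ are equi-integrable, and a subsequence converges weakly in $L^1$ to some $z$. By (iii), $\|\mathcal A_kz-\hat y_k\|_{L^1}\le2^{-k}$. As $\mathcal A_kz\to z$ in $L^1$, the whole sequence $\hat y_k$ converges strongly. By the Poincar\'e inequality, $y_k$ converges in $X$. The properties of the limit follow from (ii) and (iii).

If the sets are uniformly accessible, the same choices give $|u_k-u_{k-1}|\le2^{-k}\e$. Moreover $m_k$ can be fixed before $\delta$, so we may require $C_k^k|B^k|\le2^{-k}$. By (i),
$$
\int_\Omega|\hat y_k|^q\le C_0^q|\Omega|+\sum_{i\ge1}C_i^q|B^i|<\infty,
$$
and Fatou's lemma completes the proof.
\end{proof}

\section{Proof of Theorem 1}
Fix an admissible interval $J$, and put
$$
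\Sigma(r,P)=F(r)I-rF'(r)P,\qquad
\mathcal S_J=\{\Sigma(r,P):r\in J,\ P\in\Sym,\ P>0,\ \tr P=1\}.
$$
This set is connected. It is also open in $\Sym$: since $\tr\Sigma(r,P)=\theta(r)$ and $\theta'\ne0$ on $J$, one recovers first $r$ and then $P$ continuously from any nearby matrix. Let $Z_J=\{0\}\times\mathcal S_J$. The following proposition is the core of the paper.

\begin{prop}\label{key}
There is a set $U_J$, generated by $\overline{K_J}$, which contains $Z_J$ and is contained in the convex hull of $K_J$.
\end{prop}

The set will be built from segments that end on $K_J$.

\begin{definition}
For $p=(v,\sigma)\in\E$ and $|V|\in J$, let
$$
\Phi(V,p)=(\sigma-S(V))(V-v).
$$
We call $V$ a target of $p$ if $V\ne v$, $\Phi(V,p)=0$, and $D_V\Phi(V,p)$ is invertible. In that case $k(V)-p\in\Lambda$, and the half-open segment $[p,k(V))$ is called an arm from $p$.
\end{definition}

\begin{lem}\label{arms}
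If $O\subset\E$ is open, then the union of all arms from points of $O$ is open.
\end{lem}

\begin{proof}
For $q=k(V)+t(p-k(V))$ with $t>0$, direct computation gives
$$
\Phi(V,q)=t^2\Phi(V,p),\qquad D_V\Phi(V,q)=tD_V\Phi(V,p).
$$
So $V$ is a target of $q$ if and only if it is a target of $p$. Suppose that it is, with $p\in O$ and $0<t\le1$. By the implicit function theorem, every $q'$ near $q$ has a target $V'$ near $V$. The point $p'=k(V')+t^{-1}(q'-k(V'))$ is near $p$, so it lies in $O$. It has the target $V'$, and $q'\in[p',k(V'))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $W$ be the union of all arms from points of $Z_J$, and let $O$ be the interior of $W^{\lc}$. Let $Y$ be the union of all arms from points of $O$. We define $U_J=Y^{\lc}$.

\medskip\noindent{\bf Step 1) Arms from $Z_J$.}
Let $\mathcal S'$ be the open set of $\sigma\in\mathcal S_J$ whose least eigenvalue is simple and equals $\mu(\rho)$ for some $\rho\in J$. Let $e$ be a corresponding unit eigenvector. Since $\Phi(V,(0,\sigma))=\sigma V-\mu(|V|)V$, the vectors $V=\pm\rho e$ are zeros of $\Phi$. At these points
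$$
D_V\Phi=\sigma-\mu(\rho)I-\rho\mu'(\rho)\,e\otimes e
$$
is positive definite. So $\pm\rho e$ are targets of $(0,\sigma)$.

For $0\le t<1$ put
\begin{equation}\label{sigmat}
\sigma^t=S(\rho e)+\frac{\sigma-S(\rho e)}{1-t}.
\end{equation}
Then $\sigma^te=\mu(\rho)e$ and $(\pm t\rho e,\sigma)=(1-t)(0,\sigma^t)+t\,k(\pm\rho e)$. Consequently
\begin{equation}\label{inW}
(\pm t\rho e,\sigma)\in W\quad\textrm{if $\sigma^t\in\mathcal S_J$ and $\sigma^t>\mu(\rho)I$ on $e^\perp$.}
\end{equation}

\medskip\noindent{\bf Step 2) $\{0\}\times\mathcal S'\subset O$.}
Fix $\sigma_*\in\mathcal S'$, and $\gamma>0$ such that the compact set $\{|\sigma-\sigma_*|\le2\gamma\}$ lies in $\mathcal S'$. On this set $\rho$ and the gap above the least eigenvalue are bounded below, and $\sigma^t\to\sigma$ uniformly as $t\to0$. By \eqref{inW} there is $s_0>0$ such that $(v,\sigma)\in W$ whenever $|\sigma-\sigma_*|\le2\gamma$, $|v|\le s_0$, and $v$ lies in the lowest eigenspace of $\sigma$.

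Now let $|\sigma-\sigma_*|\le\gamma$. Take orthonormal eigenvectors $e_1,\dots,e_n$ of $\sigma$, with eigenvalues $\lambda_1<\lambda_2\le\dots\le\lambda_n$. Fix $i\ge2$ and set
$$
\xi=\frac{e_1+e_i}{\sqrt2},\quad\eta=\frac{e_1-e_i}{\sqrt2},\quad
m=\frac{\lambda_i+\lambda_1}2,\quad d=\frac{\lambda_i-\lambda_1}2.
$$
Then $\sigma\eta=m\eta-d\xi$ and $\sigma\xi=m\xi-d\eta$. The matrix $\sigma+t\,\eta\otimes\eta$ preserves the plane spanned by $\xi$ and $\eta$. Its lower eigenvalue in that plane has the eigenvector
$$
\eta+b(t)\xi,\qquad b(t)=\frac{t+\sqrt{t^2+4d^2}}{2d}.
$$
This is the least eigenvalue of the whole matrix at $t=0$. It remains so for $|t|\le\gamma$, because the least eigenvalue stays simple. Since $d$ is bounded below, there is $s_1>0$, independent of $\sigma$ and $i$, such that
$$
p_\pm=\big(s(\eta+b(\pm\gamma)\xi),\ \sigma\pm\gamma\,\eta\otimes\eta\big)\in W\qquad\textrm{for }|s|\le s_1.
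$$
The first component of $p_+-p_-$ is parallel to $\xi$, and the second annihilates $\xi$. Hence $p_+-p_-\in\Lambda$, and $W^{\lc}$ contains the midpoint
\begin{equation}\label{mid}
\Big(\frac{s}{\sqrt2}\big((\bar b+1)e_1+(\bar b-1)e_i\big),\ \sigma\Big),\qquad
\bar b=\sqrt{1+\frac{\gamma^2}{4d^2}}.
\end{equation}
Here $\bar b-1$ lies between two positive constants independent of $\sigma$ and $i$.

The fiber $\{v:(v,\sigma)\in W^{\lc}\}$ is convex, because $\R^n\times\{0\}\subset\Lambda$. It contains $\pm s_0e_1$, and the vectors in \eqref{mid} for $s=\pm s_1$ and $i=2,\dots,n$. So it contains a ball about $0$ whose radius is independent of $\sigma$. Thus $(0,\sigma_*)\in O$.

\medskip\noindent{\bf Step 3) $Z_J\subset O$.}
For $r\in J$, $|e|=1$ and small $s>0$, put
$$
\sigma_{r,s,e}=\Sigma\big(r,\,sI+(1-ns)\,e\otimes e\big).
$$
These matrices lie in $\mathcal S_J$ and tend to $S(re)$ as $s\to0$. Hence they lie in $\mathcal S'$ for small $s$.

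Let $\Sigma(r,P)\in\mathcal S_J$, and let $e_1,\dots,e_n$ be orthonormal eigenvectors of $P$. For small $s$ we can write $P=sI+(1-ns)\sum m_i\,e_i\otimes e_i$ with $m_i\ge0$ and $\sum m_i=1$. Transferring weight between $m_i$ and $m_j$ changes $\Sigma(r,P)$ by a multiple of $e_i\otimes e_i-e_j\otimes e_j$. This matrix is singular because $n\ge3$. Induction on the number of non-zero weights gives
\begin{equation}\label{split}
(0,\Sigma(r,P))\in\{(0,\sigma_{r,s,e_i}):1\le i\le n\}^{\lc}\qquad\textrm{for all small }s>0.
\end{equation}
Since $O$ is lamination convex, Step 2 yields $Z_J\subset O$.

\medskip\noindent{\bf Step 4) Approaching $K_J$.}
Fix $r\in J$, $|e|=1$ and $0<t<1$. Let $\sigma=\sigma_{r,s,e}$, and define $\rho=\rho(s)$ by $\sigma e=\mu(\rho)e$, so that $\rho\to r$ as $s\to0$. We claim that
\begin{equation}\label{zig}
(\pm t\rho e,\sigma_{r,s,e})\in W\qquad\textrm{for all small }s>0.
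\end{equation}
The matrix $\sigma^t$ in \eqref{sigmat} is a combination of $I$ and $e\otimes e$, and it tends to $S(re)$. Hence $\sigma^t>\mu(\rho)I$ on $e^\perp$ for small $s$, and
$$
\sigma^t=\Sigma\big(r',\,s'I+(1-ns')\,e\otimes e\big)\qquad\textrm{with }r'\to r,\ s'\to0.
$$
By \eqref{inW} we need only check that $s'>0$. Comparing eigenvalues in the direction $e$, and comparing traces, we get
\begin{gather*}
\mu(\rho)=\mu(r)+(n-1)s\,rF'(r)=\mu(r')+(n-1)s'\,r'F'(r'),\\
\theta(r')-\theta(\rho)=\frac{\theta(r)-\theta(\rho)}{1-t}.
\end{gather*}
As $\mu$ is decreasing, $s>0$ gives $r>\rho$. As $\theta$ is strictly monotone on $J$, the second line gives $r'>\rho$. The first line then gives $s'>0$, which proves \eqref{zig}.

\medskip\noindent{\bf Step 5) Conclusion.}
The set $U_J$ is open by Lemma \ref{arms}. By Step 3 we have $W\subset Y$, and so
$$
Z_J\subset O\subset W^{\lc}\subset U_J.
$$
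Each point of $Z_J$ is a convex combination of points $k(\pm re_i)$. Therefore $W$, $O$, $Y$ and $U_J$ all lie in the convex hull of $K_J$, which is bounded. Following the segments in the construction, we can join each point of $U_J$ within $U_J$ to the connected set $Z_J$. So $U_J$ is connected.

Let $\delta>0$ and $R=\{p\in U_J:\dist(p,K_J)<\delta\}^{\lc}$. Clearly $R\subset U_J$. Choose first $t$ near $1$ and then $s$ small. The two points in \eqref{zig} then lie within $\delta$ of $k(\pm re)$, and their difference is in $\Lambda$. So their midpoint $(0,\sigma_{r,s,e})$ lies in $R$. By \eqref{split}, $Z_J\subset R$.

An arm that lies in $U_J$ and starts in $R$ is contained in $R$, since its points near the far end belong to $R$. This gives in turn $W\subset R$, $O\subset R$, $Y\subset R$ and $U_J\subset R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $\sigma_0\in\mathcal S_J$, and $c>0$ such that $(v,\sigma_0)\in U_J$ for $|v|\le c$. Assumption \ref{ass} holds with $U_m=U_J$ for all $m$ and $K'=\overline{K_J}$, and $(g,\sigma_0)$ is a subsolution. Apply Proposition \ref{iter} to the sets
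$$
\G\big(Q,\{(v,\sigma):|\tr\sigma-\theta(r)|<1/m\}\big)
$$
of Lemma \ref{avg}. Here $Q$ runs through a countable base of balls in $\Omega$, $r\in J$ is rational, and $m\ge1$ is an integer.

We obtain a solution with $|u-g|\le\e$ and $\alpha\le|\nabla u|\le\beta$ a.e. Since $u-g\in W^{1,1}_0(\Omega)$ has a bounded gradient, its extension by zero is Lipschitz on $\R^n$. Every ball in $\Omega$ contains balls on which the mean of $\tr S(\nabla u)=\theta(|\nabla u|)$ is arbitrarily close to $\theta(\alpha)$, and others on which it is arbitrarily close to $\theta(\beta)$. As $\theta$ is continuous and strictly monotone on $[\alpha,\beta]$, the theorem follows.
\end{proof}

\section{Proof of Theorem 2}
In this section $F(r)=r^2$. Put $\LL M=(\tr M)I-2M$, so that $S(v)=\LL(v\otimes v)$. Let $U_m=U_{(0,m)}$ and $\U=\bigcup_mU_m$.

Every step in the definition of $U_J$ is monotone in $J$. The steps also commute with the scaling $(v,\sigma)\mapsto(\lambda v,\lambda^2\sigma)$, $J\mapsto\lambda J$, for $\lambda>0$. Thus the $U_m$ increase, and $\U$ is open, lamination convex and invariant under this scaling. It contains $(0,\LL M)$ for every $M>0$. The inequalities
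\begin{equation}\label{bounds}
|v|^2\le\frac{\tr\sigma}{n-2},\qquad|(v,\sigma)|\le1+\frac{1+\sqrt n}{n-2}\tr\sigma
\end{equation}
hold on $K$, hence on its convex hull, and hence on $\U$. So Assumption \ref{ass} holds with $K'=K$. We need some further points of $\U$.

\begin{lem}\label{cone}
\begin{enumerate}
\item If $p\in\U$, $b\ge0$, and $\Pi$ is an orthogonal projection of rank at least two, then $p+(0,b\,\LL\Pi)\in\U$.
\item For all $v\in\R^n$ and $\kappa>0$ we have $(v,\LL(v\otimes v+\kappa I))\in\U$.
\item There are $c_0,d>0$ such that $\U$ contains the open $d$-neighborhood of
$$
T=\big\{(v,\LL(aI+b\Pi)):\ a\ge\tfrac12,\ |v|\le c_0\sqrt a,\ b\textrm{ and }\Pi\textrm{ as in (1)}\big\}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal C$ be the set of $M\in\Sym$ with $\U+(0,\LL M)\subset\U$. It is closed under addition. It is also closed under limits: if $\mathcal C\ni M_j\to M$ and $p\in\U$, then $p+(0,\LL(M-M_j))\in\U$ for large $j$, and we may add $(0,\LL M_j)$.

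Let $M'=e\otimes e+M_\perp$, where $|e|=1$, $M_\perp e=0$, $M_\perp>0$ on $e^\perp$, and $\tr M_\perp=1$. Then $M'>0$ and $(\LL M')e=0$. Given $p=(v,\sigma)\in\U$, the point $(\lambda^{-1}v,\lambda^{-2}\sigma+\LL M')$ lies in $\U$ for large $\lambda$. By scaling, $p+(0,\lambda^2\LL M')\in\U$. Lamination convexity now gives $bM'\in\mathcal C$ for all $b\ge0$. Projections of rank two are limits of such matrices $M'$, and projections of higher rank are positive combinations of those of rank two. This proves (1).

In (2) we may assume $v=|v|e\ne0$. Let $0<t<1$ and $V=v/t$, and take $M'$ as above. The matrix $\LL(V\otimes V+M')$ has the eigenvalue $-|V|^2$ in the direction $e$ and is positive on $e^\perp$. By Step 1 in the proof of Proposition \ref{key}, there is an arm from $(0,\LL(V\otimes V+M'))$ to $k(V)$. Hence
$$
(v,\LL M_t)\in\U,\qquad M_t=V\otimes V+(1-t)M'\to v\otimes v\quad\textrm{as }t\to1.
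$$
A symmetric matrix $M$ with eigenvalues $m_i$ and orthonormal eigenvectors $e_i$ satisfies
$$
M=\sum_i\Big(\frac{\tr M}{n-1}-m_i\Big)(I-e_i\otimes e_i).
$$
By (1), every $M$ close to $\kappa I$ therefore lies in $\mathcal C$. Taking $M=\kappa I+v\otimes v-M_t$ with $t$ near $1$ proves (2).

For (3), choose $c_0$ such that $(v,\sigma)\in\U$ whenever $|v|\le2c_0$ and $|\sigma-\LL I|\le2c_0$. By scaling, the same holds whenever $|v|\le2c_0\sqrt a$ and $|\sigma-a\LL I|\le2c_0a$. Together with (1), this gives (3) with $d=c_0/2$.
\end{proof}

\begin{lem}\label{spike}
For every ball $Q\subset\Omega$ and every $m\ge1$, the following sets are accessible:
\begin{align*}
\G'(Q,m)&=\{(u,\sigma)\in X:\textrm{the mean of $u$ over some ball in $Q$ exceeds }m\},\\
\G''(Q,m)&=\{(u,\sigma)\in X:\ m<\|\tr\sigma\|_{L^{1+1/m}(Q)}\le\infty\}.
\end{align*}
\end{lem}

\begin{proof}
The first set is a union of weakly open sets. The second is weakly open because its complement is convex and, by Fatou's lemma, closed.

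Let $p_*=(0,\LL I)$. Call $w=(\phi,\tau)\in\PP(B_1)$ a \emph{profile} if $\phi\ge0$ and $\dist(p_*+\hat w,T)\le d/2$ everywhere. By Lemma \ref{radial} in the Appendix, there are profiles with $\phi(0)$ arbitrarily large.

There are also profiles with $\|\tr\tau\|_{L^{1+1/m}}$ arbitrarily large. To see this, let $\Pi$ have rank two. Then $D=\LL\Pi=2(I-\Pi)$ is singular and has positive trace. Fix $\gamma>0$ with $\gamma|D|<d/4$. Apply Lemma \ref{wave} to
$$
p_0=p_*-(0,\gamma D),\qquad p_1=p_*+(0,\lambda D),\qquad t=\frac{\gamma}{\lambda+\gamma},
$$
with a parameter smaller than $d/4$ and $t/2$. The result is a profile with $\phi=0$. For large $\lambda$ the integral $\int|\tr\tau|^{1+1/m}$ is at least a constant times $\lambda^{1/m}$.

Now let $y$ be a subsolution, $x_0$ the center of $Q$, and $\delta$ small. As in Lemma \ref{avg}, we can add an element of $\PP(B_\delta(x_0))$ with $|\phi|\le\delta$ to get a subsolution $y'$ with $\hat y'(x_0)=p_*$. Fix $r<\delta$ such that $|\hat y'-p_*|<d/2$ in $B_r(x_0)$. By Lemma \ref{cone}(3), $y'+w_{x_0,r}$ is a subsolution for \emph{every} profile $w$. Since $r$ is fixed, one choice of profile puts it in $\G'(Q,m)$ and another puts it in $\G''(Q,m)$.
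\end{proof}

\begin{prop}\label{three}
Let $(g,\sigma_0)$ be a subsolution and let $\e:\Omega\to(0,\infty)$ be continuous. For each of (a), (b), (c) there is $u\in g+H^1_0(\Omega)$ with that property, such that $u\ge g-\e$ and $S(\nabla u)-\sigma_0$ is an $L^1$ limit of divergence free fields in $C_c^\infty(\Omega;\Sym)$. In cases (a) and (b) we also have $u\le g+\e$.
\end{prop}

\begin{proof}
We apply Proposition \ref{iter}, with $Q$ running through a countable base of balls and $m$ through the positive integers.

For (a), the state of $(g,\sigma_0)$ lies in some $U_{(0,L)}$. We work in this set alone and use the same conditions as in the proof of Theorem \ref{thm1}.

For (b), we work in $\U$ and use the uniformly accessible sets $\G(Q,\{|v|>m\})$.

For (c), we work in $\U$ and use the sets $\G'(Q,m)$ and $\G''(Q,m)$. The former make $u$ essentially unbounded in $Q$. If $\nabla u$ were in $L^q(Q)$ for some $q>2$, then by H\"older's inequality the $L^{1+1/m}(Q)$ norms of $\tr S(\nabla u)=(n-2)|\nabla u|^2$ would stay bounded as $m\to\infty$. The latter sets exclude this.

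In all cases, \eqref{bounds} gives $(n-2)\int|\nabla u_k|^2\le\int\tr\sigma_k=\int\tr\sigma_0$ for the approximating subsolutions. Hence $u-g\in H^1_0(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\kappa=\delta/(n|\Omega|)$ and $\sigma_0=\LL(\nabla h\otimes\nabla h+\kappa I)$. Then $\dv\sigma_0=-2\Delta h\,\nabla h=0$ in $\Omega$, so $(h,\sigma_0)$ is a subsolution by Lemma \ref{cone}(2). Proposition \ref{three} gives solutions of \eqref{dir} of the three kinds. Each satisfies $\int\tr S(\nabla u)=\int\tr\sigma_0$, that is,
$$
\int_\Omega|\nabla u|^2=\int_\Omega|\nabla h|^2+\delta.
$$
Since $h$ is harmonic and $u-h\in H^1_0(\Omega)$, this says that $\int_\Omega|\nabla(u-h)|^2=\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\sigma_0=\LL(I+(n-1)e_n\otimes e_n)$, where $e_n$ is the last coordinate vector. Then $(0,\sigma_0)\in\U$ and $(\sigma_0+I)e_n=0$. Choose a smooth $g\ge0$ whose zero set is $A$. After multiplying $g$ by a small constant, $(g,\sigma_0)$ is a subsolution on $\Omega=B_1\setminus A$.

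Apply Proposition \ref{three} with $\e=g/2$, and extend $u-g$ and $\tau=S(\nabla u)-\sigma_0$ by zero outside $\Omega$. Then $u\in H^1(B_1)$, $u\ge g/2>0$ in $\Omega$, and $u=0$ on $A$. In cases (a) and (b) the function $u$ is continuous with $g/2\le u\le3g/2$, so its zero set is exactly $A\cap B_1$. Almost everywhere in $B_1$,
$$
S(\nabla u)+\chi_{\{u>0\}}I=(\sigma_0+I)\chi_{\{x_n>0\}}+\tau.
$$
The first term on the right is divergence free because $(\sigma_0+I)e_n=0$. The second is an $L^1(\R^n)$ limit of divergence free fields. Hence \eqref{bern} holds in $B_1$.
\end{proof}

\section{Appendix}
We construct the radial profiles used in Lemma \ref{spike}. The set $T$ and the constant $c_0$ are those of Lemma \ref{cone}.

\begin{lem}\label{radial}
There are $w=(\phi,\tau)\in\PP(B_1)$, with $\phi\ge0$ and $\phi(0)$ arbitrarily large, such that $(0,\LL I)+\hat w\in T$ everywhere.
\end{lem}

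\begin{proof}
Fix a smooth $a_0:[0,\infty)\to[\frac12,1]$ that equals $\frac12$ on $[0,\frac12]$ and $1$ on $[\frac34,\infty)$, and let $\kappa=\int_0^\infty2t(1-a_0)\,dt>0$. Let $a_1\ge0$ be smooth, non-increasing, constant near $0$ and supported in $[0,\frac12]$, with $\int_0^\infty2ta_1\,dt=\kappa$.

Under these conditions $\int\sqrt{a_1}\,dt$ can be made arbitrarily large. Indeed, for the function $\lambda\min(s^{-2},t^{-2})\chi_{\{t<1/4\}}$ the two integrals are
$$
\lambda\Big(1+2\log\frac1{4s}\Big)\qquad\textrm{and}\qquad\sqrt\lambda\Big(1+\log\frac1{4s}\Big).
$$
If the first equals $\kappa$, the second tends to infinity as $s\to0$. It remains to smooth this function and normalize it again.

Put $a=a_0+a_1\ge\frac12$ and $f(r)=r^{-2}\int_0^r2ta(t)\,dt$, so that $rf'=2(a-f)$. On $(0,\frac12]$ we have $f\ge a$, because $a$ is non-increasing there. For $r\ge\frac12$,
$$
f(r)=1+r^{-2}\int_r^\infty2t(1-a_0)\,dt\ge1\ge a(r).
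$$
Thus $b=\frac{n-2}{n-1}(f-a)\ge0$. With $r=|x|$ and $\Pi=I-r^{-2}x\otimes x$, let
$$
\sigma=\LL(aI+b\Pi)=(n-2)\Big(fI+\frac{rf'}{n-1}\Pi\Big).
$$
Since $\Pi x=0$ and $\dv\Pi=-(n-1)x/r^2$, we get $\dv\sigma=0$. The function $f$ is constant near $0$ and equals $1$ for $r\ge\frac34$. So $\tau=\sigma-\LL I$ is smooth, divergence free and compactly supported in $B_1$.

Finally choose a radial $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$, $|\nabla\phi|\le c_0\sqrt a$ and $\phi(0)\ge\frac{c_0}2\int_0^1\sqrt a\,dt$. As $\Pi$ has rank $n-1\ge2$, we have $(\nabla\phi,\sigma)\in T$ everywhere.
\end{proof}

\end{document}
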